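\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}

\begin{document}
\title{An open set of diffeomorphisms with intermingled basins on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every closed connected manifold of dimension at least $13$, and for every $N\geq2$, we construct a $C^r$-open set of diffeomorphisms, with $r$ large, each of which has exactly $N$ physical measures. Their basins cover almost every point, and each basin has positive volume in every open set. Thus Kan's phenomenon can be robust without a boundary or a symmetry. The example is infinitely renormalizable, and its renormalization is designed to remove any small perturbation.
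\end{abstract}

\section{Introduction}

Let $g$ be a diffeomorphism of a compact manifold $M$. The \emph{basin} of an invariant probability measure $\mu$ is
\[
B(\mu)=\Big\{z\in M:\ \frac1t\sum_{i=0}^{t-1}\delta_{g^i(z)}\to\mu\ \text{ weakly}\Big\},
\]
and $\mu$ is \emph{physical} if $B(\mu)$ has positive volume. Several basins are \emph{intermingled} if each of them has positive volume in every non-empty open subset of $M$. This cannot happen for Axiom~A systems, whose basins are open up to null sets \cite{R}.

Intermingled basins were discovered in \cite{AYYK,K}. Kan's examples are robust among maps of a manifold with boundary, because the boundary carries the physical measures; see also \cite{IKS}. Examples on closed manifolds, with any finite number of basins, were given by Dolgopyat, Viana and Yang \cite{DVY} and by Bonatti and Potrie \cite{BP}. Ures and V\'asquez \cite{UV} asked how robust the phenomenon can be when there is no boundary, and showed that it is not robust in a natural class of partially hyperbolic diffeomorphisms of $\mathbb T^3$. Cheng, Gan and Shi \cite{CGS} constructed an example on $\mathbb T^3$ which is robustly transitive, but there a perturbation breaking an invariant torus leaves a single physical measure.

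Other kinds of non-hyperbolic attraction are known to be locally generic \cite{Sh}, or to persist along finite-dimensional families \cite{Be,MT}. As far as we know, no open set of diffeomorphisms of a closed manifold was known to have intermingled basins. We construct one.

\begin{theorem}\label{main}
For every $D\geq13$ there is $r<\infty$ with the following property. Let $M$ be a closed connected manifold of dimension $D$, and let $N\geq2$. There are $f\in\diff^\infty(M)$ and a neighbourhood $\mathcal U$ of $f$ in $\diff^r(M)$ such that, for every $g\in\mathcal U$:
\begin{enumerate}
\item $g$ has exactly $N$ physical measures, and the union of their basins has full volume;
\item these basins are intermingled.
\end{enumerate}
\end{theorem}

\begin{remark}
The set $\mathcal U\cap\diff^\infty(M)$ is non-empty and $C^\infty$-open. The supports of the physical measures are pairwise disjoint, so by item~2 none of them is Lyapunov stable. We have not tried to optimize $r$ or $D$. The theorem says nothing about low dimension, low regularity, or robustness among partially hyperbolic systems.
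\end{remark}

The construction has two parts. First we build a map $F$ with a periodic cell whose return map is a rescaled copy of $F$. The return map is a long composition, arranged so that any perturbation of $F$ cancels to first order. Hence every nearby map contains infinitely many nested copies of $F$, all with the same accuracy (Proposition~\ref{renorm}). Second, $F$ contains an expanding one-dimensional system which joins each copy to the next. Along it, orbits perform a random walk with a drift towards small scales (Proposition~\ref{walk}). We join $N$ such towers at the top, and show that almost every point outside a nowhere dense set enters this walk (Proposition~\ref{flush}).

Several ideas are borrowed. A random walk across scales produces the wild attractors of Bruin, Keller, Nowicki and van Strien \cite{BKNS}. A machine that reproduces itself from a table goes back to von Neumann \cite{vN}, and self-simulation as a way of correcting errors is due to G\'acs \cite{G}. Words whose unknown errors cancel are used in quantum control \cite{KV,BG}. Approximation of arbitrary maps by renormalized iterations is the subject of Turaev's work \cite{T}. The expanding system is modelled on the branched manifolds of Williams \cite{W}.

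\medskip
\noindent\emph{Outline of the paper}: Section~\ref{pre} constructs words that approximate a given map at a small scale and cancel their own errors. Section~\ref{constr} constructs the example. Its properties are summarized at the beginning of Section~\ref{proofs}, where Theorem~\ref{main} is proved.

\section{Preliminaries}\label{pre}

The construction depends on $\lambda=2^{-\nu}$ and on integers $p,n_0,A',A,m,L,K$. They are chosen in this order, each large with respect to the preceding ones, and $\lambda$ is chosen last. Put
\[
n=\lambda^{-n_0},\qquad \eta=\lambda^{A'},\qquad r=m+p,\qquad \delta=\lambda^L .
\]
Exponents denoted by $C$ depend only on $D$, and those denoted by $C_p$ only on $D$ and $p$. We take $n\geq\lambda^{-2C_p}$. Multiplicative constants may depend on everything except $\lambda$, and are usually absorbed into powers of $\lambda$.

A bound is \emph{polynomial} if it is $\lambda^{-b}$ with $b$ independent of $L$ and $K$. A quantity is \emph{negligible} if it is below any prescribed power of $\lambda$ once $K$ is large. We often use the following consequence of the chain rule. Suppose that polynomially many maps have polynomial $C^2$ bounds on all their consecutive compositions. Then perturbing each map by $n^C\delta$ in $C^1$ changes these compositions by less than $\delta^{1/2}$ in $C^1$.

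\subsection{Gates and words}

Write the points of $\R^D$ as $(\zeta_1,\zeta_2,\zeta_3,y,x)$, where
\[
\zeta_1,\zeta_2,\zeta_3,y\in\R^2,\qquad x=(v,w,u)\in\R^2\times\R^{D-11}\times\R .
\]
The three \emph{slabs} are the coordinate spaces $(\zeta_i,y,x)$. A \emph{gate} is the time-one map of a smooth compactly supported vector field on a slab. It neither changes nor depends on the other four coordinates. The field may depend on $\lambda$, but it must stay in a bounded subset of $C^\infty_c$. We write $g_\lambda(z)=\lambda g(z/\lambda)$, and call the coordinates $z/\lambda$ \emph{$\lambda$-units}.

In each slab, with coordinates $z_1,z_2,\dots$, consider the obvious vector fields with the following time-one maps:
\begin{itemize}
\item the translations $t_i:z\mapsto z+\lambda e_i$;
\item the quarter turns of the coordinate planes, and the twist $q$ which rotates $(z_2,z_3)$ by the angle $\pi z_1/2$;
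\item the dilations $d_i:z_i\mapsto2z_i$, and the map $\psi:z_2\mapsto2^{z_1}z_2$.
\end{itemize}
Multiply these fields by radial cut-offs which equal $1$ near $0$ and are supported in the unit ball. The cut-off $\chi$ of the first group is supported where the second group is uncut. The second group is supported in $|z|\leq1/10$, and the third is uncut on $|z|\leq1/2$.

The \emph{letters} are the time $\pm\lambda^k$ maps of these fields, $0\leq k\leq K$, together with three letters that act as the identity: the \emph{idle} letter and the \emph{moves} $\up,\dn$. The moves change an auxiliary integer, the \emph{position}, by $\pm1$. A word is identified with the composition of its letters.

We say that a word \emph{realizes} $g$ if it has length at most $\lambda^{-C}$ and:
\begin{itemize}
\item[(a)] its distance to $g_\lambda$ in $C^k(\R^D)$ is negligible, for each fixed $k$;
\item[(b)] its partial products and their inverses have derivatives of order $k$ bounded by $\lambda^{-Ck}$ on $\R^D$;
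\item[(c)] in $\lambda$-units and on any fixed ball, its partial products are bounded and $\lambda^{-1/2}$-Lipschitz, and pulling back by them multiplies $C^k$ norms, $k\leq r+1$, by at most $\lambda^{-1}$.
\end{itemize}

We use the product formulas of Suzuki \cite{Su}. For every order $P$ and vector fields $V_1,\dots,V_s$, there is a composition of $O_P(s)$ flows of the $V_i$, for times which are bounded multiples of $\tau$, that agrees with $\exp(\tau\sum V_i)$ up to order $P$ in $\tau$. By Taylor's formula the $C^k$ error is $O((\tau\sum\|V_i\|_{C^{k+P+1}})^{P+1})$.

\begin{lemma}\label{approx}
Every gate is realized by a word without moves.
\end{lemma}

\begin{proof}
Let $V$ be the field of $g_\lambda$. After a quarter turn, each of its components has the form $U\partial_j$ with $j\neq1$. With $a=\log2$,
\[
aU\partial_j=(\partial_jU\,\partial_1-\partial_1U\,\partial_j)+(-\partial_jU\,\partial_1+(\partial_1U+aU)\,\partial_j).
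\]
The first term preserves $dz$. The second preserves $2^{z_1}dz$, so its push-forward by $\psi$ preserves $dz$. Thus $V$ is a sum of pull-backs, by words of bounded length, of divergence-free fields $V'$ supported in a ball of radius $O(\lambda)$.

Expand $V'$ in a Fourier series of period $10$ and multiply by $\chi$. This writes $V'=\chi V'$ as a sum of fields $\chi(z)\cos(\xi\cdot z+\phi)\,b$ with $b\perp\xi$. For any fixed $\varepsilon>0$, the terms with $|\xi|>\lambda^{-1-\varepsilon}$ contribute less than any power of $\lambda$, and we discard them. The pull-back of $\chi\partial_2$ by the twist flow is $\chi\cdot(\cos\alpha z_1\,\partial_2-\sin\alpha z_1\,\partial_3)$, with $\alpha\in\R$ arbitrary. So each remaining term is a sum of two multiples of conjugates of $\chi\partial_2$ by a rotation and a twist.

In $\lambda$-units the $C^k$ norms of all these fields have sum $O_k(\lambda^{-1})$. Apply the product formula $\lambda^{-3}$ times, with $\tau=\lambda^3$ and $P$ large. Then approximate each real time by its expansion in powers of $\lambda$, using formal inverses for the conjugating words. This gives (a) and the bound on the length.

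A partial product is a map close to the flow of $V$, followed by a bounded number of flows of the listed fields. Only a twist runs for an unbounded time, which is $O(\lambda^{-1-\varepsilon})$, and its derivatives grow polynomially in time. This gives (b). In $\lambda$-units its angle is $O(\lambda^{-\varepsilon})z_1$, which gives (c) for small $\varepsilon$.
\end{proof}

\subsection{Words that cancel their errors}

An \emph{error system} is a family $e(a,k,\theta)$ of vector fields on a fixed neighbourhood of $0$. Here $a$ is a letter, $k$ is a position, and $\theta$ is a real parameter which advances by a small number $\omega$ with each letter. Its norm $\|e\|$ is the supremum of the $C^r$ norms in $(\theta,z)$. We think of the letter $a$ as being replaced by $a\circ(\id+e)$. The first-order error of a word $\mathbf w=a_\ell\cdots a_1$ that visits the positions $k=k_0,k_1,\dots,k_\ell$ is
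\[
E_{\mathbf w}(k,\theta)=\sum_{t=0}^{\ell-1}(a_t\cdots a_1)^*e(a_{t+1},k_t,\theta+t\omega).
\]
A change of coordinates $\id+X(k,\theta)$ alters it by the \emph{coboundary}
\[
\partial_{\mathbf w}X(k,\theta)=\mathbf w^*X(k_\ell,\theta+\ell\omega)-X(k,\theta).
\]
Let $\cP$ be the space of polynomial vector fields of degree less than $m$, and let $J$ be the Taylor projection at $0$ onto $\cP$. For a finite composition $h$ of gates, define $T_h\in\operatorname{End}\cP$ by $T_he=J(h^*e)$.

\begin{lemma}\label{convex}
The convex hull of the operators $T_h$ contains $0$ in its interior.
\end{lemma}

\begin{proof}
Every orientation preserving $m$-jet at $0$ is the jet of some $h$. Indeed, the affine fields of the slabs generate all affine fields, and the linear conjugates of $z_1^k\partial_1$ and $z_1^k\partial_2$ span the homogeneous fields of degree $k$.

Suppose that a non-zero linear functional is non-negative on all $T_h$. Write it as $\sum\varphi_i(T_hP_i)$, where $(P_i)$ is a basis of $\cP$. Let $k$ be the largest degree on which some $\varphi_i$ is non-zero.

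If $k\geq1$, take $h(z)=a+S^{-1}(z+Q(z))$, with $\det S>0$ and $Q$ homogeneous of degree $k+1$. The terms of degree at most $k$ of $h^*P_i$ depend on $Q$ only through $-DQ(z)\,SP_i(a)$. Positivity for all $Q$ forces $\sum\varphi_i(DQ\cdot SP_i(a))=0$. By linearity this holds for all matrices $S$. Taking $S$ of rank one, we get $\sum\varphi_i(\partial_bQ)P_i(a)=0$ for all vectors $a,b$. Hence $\varphi_i(\partial_bQ)=0$ for every $i$. The fields $\partial_bQ$ span the fields of degree $k$, a contradiction.

If $k=0$, take $Q=0$. Matrices of positive determinant generate all matrices as a convex cone, so $\sum\varphi_i(SP_i(a))=0$ for all $S$. We conclude in the same way.
\end{proof}

The next lemma says that, up to a coboundary, the errors of the letters are determined by the errors of words equal to the identity.

\begin{lemma}\label{rigid}
There is a list $\cR$ of boundedly many words, which have no net move, equal the identity on $\R^D$ and realize it, with the following property. Let $e$ take values in $\cP$ and be independent of $\theta$. There is $X(k)\in\cP$, depending linearly on $e(\cdot,k)$, such that for every letter $a$,
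\begin{equation}\label{known}
e(a,k)-\partial_aX(k)=\sum_{R\in\cR}\mathcal L_{a,R}\,JE_R(k)+O(\lambda^{m-C}\|e\|),\qquad\|\mathcal L_{a,R}\|\leq\lambda^{-C},
\end{equation}
in $\lambda$-units on any fixed ball. The operators $\mathcal L_{a,R}\in\operatorname{End}\cP$ do not depend on $e$. Only words $R$ confined to the positions visited by $a$ occur. Moreover $\|X\|\leq\lambda^{-C}\|e\|$ and $E_R=JE_R+O(\lambda^{m-C}\|e\|)$.
\end{lemma}

\begin{proof}
The words below have length $O(\lambda^{-1})$. Their partial products are bounded in $C^\infty$ and move $0$ by $O(\lambda)$. So in $\lambda$-units all fields that occur equal their Taylor polynomials up to $O(\lambda^{m-C}\|e\|)$, and we may compute in $\cP$. Call a field \emph{known} if it has the form of the right side of \eqref{known}. Put the idle letter and all words $a^{-1}a$ in $\cR$. The error of $a^{-1}$ is then determined by that of $a$, up to known fields.

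\emph{Local relations.} Consider finitely many such words $R$ which equal the identity on a ball $O\ni0$ independent of $\lambda$. We enlarge $\cR$ so that each $E_R$ is known. Let $\Delta$ be a product of dilations equal to $2\id$ near $0$. Take quarter turns $a_1,a_2,a_3$ of the variables $x$, one from each slab, such that $G=[[a_1,a_2],a_3]$ is non-trivial near $0$. Each $a_i$ preserves $\zeta_1,\zeta_2,\zeta_3$, and is trivial when $|\zeta_i|$ or $|(y,x)|$ exceeds $1/10$. So $G$ has compact support in $\R^D$, and a conjugate $G_0$ of $G$ by a fixed power of $\Delta$ is supported well inside $O$.

Let $G'$ run through conjugates of $G_0$ by products of quarter turns and at most one $t_i$. The word $[R,G']$ equals the identity on all of $\R^D$, and we put it in $\cR$. Then $G'^*E_R-E_R$ is known. The quarter turns generate a finite group acting irreducibly. Hence the germs $G'$ generate a lattice of translations, and their linear parts fix no non-zero vector. So they fix no non-zero polynomial field, and $E_R$ is known.

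\emph{The relations.} On fields of degree $k$, $\Delta^*$ is multiplication by $2^{k-1}$. We can therefore choose the non-linear components of $X$ so that, after subtracting the coboundary, $E_\Delta$ is linear. Choose one letter $t_i$ for each direction of $\R^D$, and choose the linear component of $X$ so that $E_{t_i}(0)=0$. We show that all errors vanish if those of the following local relations do. Each step inverts a linear map with bounded inverse, so this proves \eqref{known}.
\begin{itemize}
\item The relation $\Delta t_i=t_i^2\Delta$ gives
\[
t_i^*E_\Delta-E_\Delta+E_{t_i}=\Delta^*(t_i^*E_{t_i}+E_{t_i}).
\]
Comparing terms of top degree shows that $E_{t_i}$ is constant, hence zero. Then $t_i^*E_\Delta=E_\Delta$ for all $i$, so $E_\Delta=0$. The copies of $t_i$ in other slabs equal $t_i$ near $0$, so their errors vanish too.
\item A letter $a$ with linear germ commutes with $\Delta$, so $E_a$ is linear. If $a$ is a quarter turn or some $d_j$, then $at_ia^{-1}$ is a product of translations. So $t_i^*E_a=E_a$ and $E_a=0$.
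\item Suppose that $a^{1/\lambda}$ is a letter with zero error. Then the average of $(a^j)^*E_a$ over $0\leq j<1/\lambda$ vanishes. If $a$ is linear, this average is invertible on linear fields, since it is taken over at most a quarter turn or one doubling. If $a$ belongs to the flow of $t_i$, $q$ or $\psi$, it is unipotent on $\cP$. So $E_a=0$.
\item Let $a$ be $q$ or $\psi$. Then $at_1=t_1sa$ for a linear letter $s$, so $E_a$ does not depend on $z_1$. Since $a$ commutes with the doubling of all variables other than $z_1$, we get $E_a=\gamma\partial_1+E'$, with $E'$ a linear field in those variables. Finally $ad_1=d_1a^2$ gives $d_1^*E_a=a^*E_a+E_a$. Hence $\gamma=0$ and then $E'=0$.
\item The preceding steps apply at both ends of a move. A move commutes with every $t_i$ and with $\Delta$. So its error is both constant and linear, hence zero.\qedhere
\end{itemize}
\end{proof}

\begin{proposition}\label{zoom}
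There is a power of two $\ell\leq\lambda^{-C_p}$ such that every gate or move $g$ has a word $\hat g$ of length $\ell$ with the following properties.
\begin{enumerate}
\item $\hat g$ realizes $g$ at scale $\lambda^p$, that is, (a)--(c) hold with $\lambda^p$ in place of $\lambda$. The word of a gate has no moves. The word $\hat\up$ goes from position $0$ to position $1$ and visits no other.
\item For every error system $e$ there are polynomial fields $X(k,\theta)$, of size at most $\lambda^{-C_p}\|e\|$ and with the same periods in $k$ and $\theta$ as $e$, such that for all $g$,
\[
\|E_{\hat g}-\partial_{\hat g}X\|_{C^r}\leq\lambda^{-C_p}(\omega^{p-1}+\lambda^m)\|e\|
\]
in $\lambda^p$-units on any fixed ball.
\end{enumerate}
\end{proposition}

\begin{proof}
We first pass from scale $1$ to scale $\lambda$. By Lemma~\ref{convex} there is a finite set $\mathcal H_0$ such that $0$ is interior to the convex hull of the $T_h$, $h\in\mathcal H_0$. Each $h$ is joined to the identity by a smooth path of compositions of gates. So there are paths $h_i(s)$ such that the derivatives of $T_{h_i(s)}$ at $s=0$ form a basis of $\operatorname{End}\cP$. Let $\mathcal H$ consist of $\mathcal H_0$, the $h_i(0)$, and the $h_i(\lambda^k)$ with $1\leq k\leq m$. Let $\bar h$ be a word realizing $h$.

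Form the word that first applies $\bar h^{-1}R^{\mu(R,h)}\bar h$, for all $h\in\mathcal H$ and all $R\in\cR$ confined to the positions of $g$. It then applies a word realizing $g$, or the move $g$. Let $e$ and $X$ be as in Lemma~\ref{rigid}. Up to $O(\lambda^{m-C}\|e\|)$, the Taylor polynomial of the error of this word, minus the coboundary, is
\[
\sum_R\Big(\mathcal L_R+\sum_h\mu(R,h)T_h\Big)JE_R .
\]
Here $\|\mathcal L_R\|\leq\lambda^{-C}$, and $\mathcal L_R$ depends neither on $e$ nor on the multiplicities $\mu$.

We choose integers $\mu\geq0$ making each bracket $O(\lambda^m)$. The total $\sum_h\mu(R,h)$ can be any prescribed integer above a suitable $\lambda^{-C}$. Start with multiplicity $\lambda^{-2}$ on $\mathcal H\setminus\mathcal H_0$. By convexity there are real multiplicities on $\mathcal H_0$ that cancel the bracket and give the prescribed total. Rounding them leaves an error $O(1)$. If the error is $O(\lambda^{k-1})$, transferring $O(\lambda^{-1})$ units between $h_i(0)$ and $h_i(\lambda^k)$, for each $i$, reduces it to $O(\lambda^k)$. Since the idle letter belongs to $\cR$, we can choose the totals so that all these words have one length, a power of two at most $\lambda^{-C}$.

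Now let $e$ be polynomial in $z$ but depend on $\theta$. Define $X(k,\theta)$ from $e(\cdot,k,\theta)$, and let $e'$ be the error of the new word minus the coboundary, in $\lambda$-units. It is linear in the values of $e$ at the parameters $\theta+t\omega$. On a fixed ball it is bounded by $\lambda^{-C}$ times the coefficients of $e$. Freezing the parameter at $\theta$ and using the previous paragraph, we get
\begin{equation}\label{onezoom}
\sup|\partial_\theta^iJe'|\leq\lambda^{-C}\big(\omega\sup|\partial_\theta^{i+1}e|+\lambda^m\sup|\partial_\theta^ie|\big).
\end{equation}

Letters are gates, so the new words form an alphabet at scale $\lambda$, up to negligible errors, with error system $e'$. Perform the substitution $p$ times. Before each substitution replace the errors by their Taylor polynomials in $z$, whose coefficients are $C^p$ in $\theta$. By (c), the discarded remainders contribute at most $\lambda^{m-C_p}\|e\|$ to the final $C^r$ norm. Apply \eqref{onezoom} to the first $p-1$ substitutions, and the bound on a fixed ball to the last. The required $X$ is the sum of the $p$ changes of coordinates.
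\end{proof}

\section{Construction of the example}\label{constr}

We construct a composition of gates $F$, called the \emph{step}. Put $Z=(\zeta_1,\zeta_2,\zeta_3,y)$ and $\rho=|(v,w)|$. Operations are described where they are uncut, and are cut off by multiplying their vector fields by bump functions.

We follow two rules. First, a gate that is iterated $O(\nu)$ times moves one group of variables radially, with derivative bounded by an absolute constant. The other variables enter it only as preserved parameters. Second, the one-dimensional fields below vanish at the ends of their supports like a multiple of $e^{-1/s}$. On an interval where such a field $b$ has no other zeros, its flow satisfies
\begin{equation}\label{creep}
t^{-3}\leq(\exp tb)'\leq t^3\qquad\text{for large }t.
\end{equation}
Indeed, the derivative is the ratio of the values of $b$ at the two ends of the orbit, and $|b'|\leq1/t$ wherever $|b|\leq t^{-2}$.

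\subsection{Clocks and tables}

The planes $\zeta_1,\zeta_2,\zeta_3$ are the \emph{fast}, \emph{middle} and \emph{slow clocks}. Each carries $n$ equally spaced marks on a circle of radius $10$, with mark $0$ at the origin. The plane $y$ is the \emph{register}. Its values form a finite set $Y_1\times Y_2\times\Z/s_0$, independent of $\lambda$, which we embed in $20\Z^2$ with the zero value at the origin.

A \emph{configuration} consists of three marks $\beta,j,i$ and a register value. It is \emph{legal} if that value is $(0,0,s)$ for some $s$. There are $T=s_0n^3$ legal configurations. We regard $\kappa=(s,i)$ as a counter in $\Z/s_0n$.

Near a configuration we use \emph{cell coordinates}: rotate each mark to the origin and multiply the clock variable by $n$, subtract the register value from $y$, and keep $x$. Let $W$ be the set of points which satisfy $|\zeta_1|,|\zeta_2|,|\zeta_3|,|y|,\rho,|u|\leq2$ in the cell coordinates of a legal configuration. Define $W^+$ in the same way with $5/2$.

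Fix a radial gate with Lipschitz constant $2$ in a clock variable, which doubles that variable on the disc of radius $7$. A \emph{local operation} is a bounded composition of gates supported in that disc, conjugated by $\log_2n$ iterates of the radial gate. It acts only at mark $0$, in cell coordinates.

The step is divided into strings of $O(\nu)$ gates called \emph{gadgets}. A \emph{pass} over a clock consists of $n$ gadgets. Each is a local operation, possibly trivial, followed by the backward rotation of that clock by one mark. So its $i$-th gadget acts exactly when the clock shows $i$. Local operations are supported where the rotations and radial gates are uncut. Every other operation is a single gadget, padded with identity gadgets to length $n$ and also called a pass.

A local operation can permute the discs of radius $6$ about the register values by translations, whenever the clock is within cell distance $6$ of its mark. Fix two generators of the symmetric group of $Y_1$. Any table which assigns a permutation of $Y_1$ to each mark of a clock can then be applied by $|Y_1|!$ passes, using three kinds of gadgets. We call this \emph{reading} the table. The number of kinds of gadgets in the whole step will be an absolute constant.

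Fix products of discs $\cZ_1\Subset\cZ_2$ in the variables $Z$. The interior of $\cZ_1$ contains all cells, and the supports of all operations that move $Z$ other than contractions towards $0$. Unless stated otherwise, operations are uncut for $Z\in\cZ_2$, $\rho\leq100$ and $|u|\leq300$. Let $\cB$ be a product of balls whose projection to each slab contains all supports. The \emph{inner coordinates} near a configuration are the cell coordinates divided by $\lambda^{2p}$.

\subsection{The track and the hub}\label{hubsec}

Fix a small constant $c$, which is a power of two, and a large constant $\Lambda$.

\emph{The track.} In the $v$-plane take a smooth closed curve $\cC$, contained in a narrow sector about the $v_1$-axis and in the strip $20c\leq v_1\leq20$. It meets the sides of the strip in vertical segments $S^-\subset\{v_1=20\}$ and $S^+=cS^-$, and it is radial for $2\leq\rho\leq15$. Its \emph{neighbours} $c\,\cC$ and $c^{-1}\cC$ share with it the segments $S^+$ and $S^-$. The \emph{track} is the union of these three curves.

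Parametrize $\cC$, and by scaling its neighbours, by a length $\vartheta$. The segments $S^\pm$ have length $\Lambda$, the rest has length independent of $\Lambda$, and $|d\vartheta|=|d\rho|$ for $3\leq\rho\leq7$. Near a shared segment $S$, both curves are parametrized by the same function of $v_2$, up to sign and a constant. Adding a unit arc at each end of $S$, on both curves, gives the \emph{extended segment}. Removing a unit arc at each end gives the \emph{main interval}. The arcs between the main interval and the ends of the extended segment are the \emph{collars}.

Choose a smooth covering $h:\cC\to\cC$, of degree bounded independently of $\Lambda$, such that:
\begin{itemize}
\item $h'\geq1$ everywhere;
\item $h$ maps both main intervals into $S^+$, with $h'\geq1+1/\Lambda$;
\item $h'\geq10N\Lambda$ outside the main intervals and the arcs $3.5\leq\rho\leq6.6$;
\item $h$ is the identity for $4\leq\rho\leq6.5$, and moves the arcs $6.5\leq\rho\leq6.6$ by at most $0.1$;
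\item $h$ sends the ends of each extended segment to the corresponding ends of its shared segment.
\end{itemize}
Extend $h$ to the neighbours. On the extended segments it is the same function of $\vartheta$. Beyond them it maps the neighbour to itself, with slope at least $1$, and it is the identity after one more unit of length. These modifications take place close to $S^\pm$.

Fix $\iota\ll c$, and call the $\iota$-neighbourhood of the track in the variables $(v,w)$ the \emph{tube}. Extend $h$ to a smooth map $\Phi$ of the $v$-plane, equal to the identity for $\rho\leq11c$ and $\rho\geq40$. Within $2\iota$ of the track and for $12c\leq\rho\leq31$, it is $h$ composed with a projection to the parameter $\vartheta$. On the rest of the tube it moves points by $O(\iota)$.

\emph{The hub.} This is the composition
\[
H=\Pi^{-1}\circ\mathrm{Wind}\circ\mathrm{Sort}\circ\mathrm{Kick}\circ\mathrm{Sort}\circ\Pi
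\]
of the following operations.
\begin{itemize}
\item $\Pi$ dilates each of $\zeta_1,\zeta_2,\zeta_3,y,x$ by $O(\nu)$ iterates of a radial gate, supported where that variable has norm at most $1$. It sends the point with inner coordinates $z\in2\cB$ at the zero configuration to $cz$. It is uncut for $|y|\leq5$ and trivial for $|y|\geq6$.
\item Sort is the flow, for time $A\nu$, of an odd field in $u$. For $u>0$ this field is negative on $(5c,10c)$, positive on $(10c,300)$ and zero elsewhere, with derivative $\log2$ at $10c$.
\item Kick adds to $u$ the sum of five \emph{penalties} with values in $[0,1]$, multiplied by $20c$. The first vanishes for $\rho\leq8c$ and within $\iota/2$ of the track, and equals $1$ outside the tube for $\rho\geq9c$. Each of the others belongs to one plane of $Z$. It vanishes near the disc of $c\cZ_1$ and equals $1$ outside that of $c\cZ_2$. These four are multiplied by a function of $\rho$ which vanishes on $[4.2,6.1]$ and equals $1$ outside $[4,6.2]$. Sort and Kick are uncut for $|y|\leq4$ and trivial for $|y|\geq5$.
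\item Wind multiplies $(w,u,Z)$ by $\eta$, adds $v-\Phi(v)$ to the first two coordinates of $w$, subtracts these two coordinates from $v$, and multiplies $(w,u,Z)$ by $\eta$ again. It is supported in $v_1\geq10c$, $\rho\leq100$, $|u|\leq1$, $|y|\leq2$, and it does not move a clock lying outside its disc of $\cZ_1$. It is uncut for $v_1\geq11c$, $\rho\leq90$, $|u|\leq1/2$, $Z\in2c\cZ_2$.
\end{itemize}
Where it is uncut, Wind is $O(\eta)$-close in $C^1$ to the map that sends $v$ to $\Phi(v)$ and all other variables to $0$.

In inner coordinates let $Q=\{\rho\leq3,\ |u|\leq3,\ Z\in\cZ_1\}$. Near $Q$, the gates of $\Pi^{\pm1}$ act linearly and all other gates of $H$ act trivially. So $H$ is the identity there.

\subsection{The step}

The step $F$ begins and ends with an identity gate. In between it applies the following blocks, in this order.
\begin{enumerate}
\item \emph{Drift.} This is the time-one map $\sigma$ of a radial field $b(\rho)\partial_\rho$. The function $b$ is positive exactly on $(3,7)$ and increasing on $(3,4)$, and $\sigma(3.9)\geq6.3$.
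\item \emph{Guard.} In each plane of $Z$, about each mark or legal register value, apply an outward radial flow. In cell coordinates it is supported between the radii $3$ and $6$, and sends $4$ beyond $5$. Then, for each plane, add to $u$ a function with values in $[0,30]$. It equals $0$ within radius $4$ of these points and $30$ outside radius $5$. For a clock, this is done by adding $30$ and then making a pass.
\item \emph{Erasure.} Multiply $Z$ by $\eta$ where $\rho\geq6$. This is trivial for $\rho\leq5$.
\item \emph{Execution}, described below.
\item $\mathrm{Flag}^{-1}\circ H\circ\mathrm{Flag}$. The operation Flag computes three register bits in turn, each from the preceding one and one more clock. They record whether $\kappa\neq0$, whether $(\kappa,j)\neq0$, and whether $(\kappa,j,\beta)\neq0$.
\end{enumerate}
Guard, Execution and Flag are uncut for $\rho\leq4.3$ and trivial for $\rho\geq5$. Because of Flag, among legal configurations the hub acts only at the zero one.

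We now use the words of Proposition~\ref{zoom} twice. The \emph{tick word} of a letter $a$ has $n$ letters. It is $\hat a$, followed by copies of $\widehat{\id}$ and one copy of $\hat\up$. If $a$ is a move we take $\widehat{\id}$ in place of $\hat a$. To form the \emph{column word} of a gadget, write down the words $\hat g$ of its gates, then copies of $\widehat{\id}$ and one copy of $\hat\up$, to a total length $n/2$. Then insert an idle letter before each letter. These words fit because $\ell\leq\sqrt n$.

The step will consist of $s_0$ passes. Let $\gamma(\kappa)$ be its $\kappa$-th gadget. Execution does the following.
\begin{itemize}
\item It reads $\gamma(\kappa)$ into the register, then the $j$-th letter $a'$ of the column word of $\gamma(\kappa)$, then the $\beta$-th letter $a$ of the tick word of $a'$.
\item It applies $a$ to the cell coordinates. This takes one pass over each clock, since a letter involves one slab. Then it undoes the three readings, in reverse order.
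\item If $a=\up$, it applies to $\kappa$ the move, if any, in place $j$ of the column words, and then adds $1$ to $j$. If $a=\dn$, it does the inverse.
\item It adds $1$ to $\beta$.
\end{itemize}
The places of the moves are the same in all tick words, and the same in all column words. So the third item can be carried out as follows. Read the move from $\beta$. If it is $\dn$, decrease $j$. Read the move from $j$, change $\kappa$ accordingly, and undo this reading. If the first move is $\up$, increase $j$. Undo the first reading. A clock is changed by a rotation whose angle depends on the register, and the carry from $i$ to $s$ is a pass over the slow clock.

\emph{The definition is not circular.} Let $Y_1$ hold the name of a gadget, two letters, two moves and the three bits. All passes other than those that read or unread $\gamma(\kappa)$ are called \emph{ordinary}. Their number is fixed by $|Y_1|$. Let $U(i)$ be the binary string that lists the $i$-th gadgets of the ordinary passes and says whether $i=0$. Let $Y_2$ hold one such string.

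To read $\gamma(\kappa)$, copy $U(i)$ into $Y_2$. For each bit this takes one pass that flips the first bit of $Y_2$ at the appropriate marks, and one that shifts $Y_2$ cyclically. Then apply a fixed permutation of the register which adds the name of $\gamma(s,i)$ to $Y_1$, and erase $Y_2$ in the same way. This permutation exists because the $i$-th gadget of \emph{every} pass, including these, is a fixed function of $s$ and $U(i)$.

Thus the gates depend on the sizes of the tables but not on their contents. The gates determine the column words, these determine the ordinary passes, and those determine $U$.

Execution permutes the legal configurations in one cycle of length $T$. The place in this cycle is the \emph{phase}. Call $n$ consecutive steps a \emph{tick}. Once the moves of a tick or column word have begun, its remaining letters are the same for all such words. Hence, starting from phase $0$, the letters executed in $T$ steps spell the gates of $F$, each expanded twice.

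\begin{lemma}\label{bounds}
Every composition of consecutive gates of $F$ has polynomial $C^k$ bounds for each $k$, and Jacobian at least $\eta^C$.
\end{lemma}

\begin{proof}
During a pass, a point meets the support of at most one local operation. So a complete pass has bounded derivatives after the clock variables are multiplied by $n$, except where its rotations are cut off. There it only turns one clock by an angle depending on preserved quantities. The number of passes therefore affects only the multiplicative constants. An incomplete pass, or $\Pi^{\pm1}$, has derivative and inverse derivative at most $n^C$. The contractions have Jacobian at least $\eta^C$. By \eqref{creep}, Sort has Jacobian at least $(A\nu)^{-3}$.
\end{proof}

\subsection{Renormalization}

Let $f_1,f_2,\dots$ be the gates of $F$, in order. A \emph{system} is a sequence of maps $f_i\circ(\id+E_i)$ on $\cB$ with $\|E_i\|_{C^r}\leq\delta$. For the first and last gates we allow the larger bound $n^{C_*}\delta$, where $C_*$ is fixed below. A step of a system is the composition of its maps.

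\begin{proposition}\label{renorm}
Given a system, start at a point of $W^+$ of phase $0$ and apply $T$ steps, stopping before the hub of the last step. In inner coordinates this map is $\delta^{1/2}$-close to $F$ in $C^1$.

Moreover there is a new system with the following property. After a smooth change of the inner coordinates, $\delta^{1/2}$-close to the identity, its step coincides with the complete $T$ steps at all points of $\cB$ whose image lies in $Q$.
\end{proposition}

\begin{proof}
On $W^+$, Drift, Guard and Erasure are trivial. The first statement follows from Proposition~\ref{zoom}(1) and Lemma~\ref{bounds}. Here it matters that our words approximate their targets on all of $\R^D$.

Cut the $T$ steps into pieces, one for each gate of $F$. Each piece is that gate, in inner coordinates, up to an error which we estimate on $2\cB$.

\emph{The errors of one step.} Leave aside the hub at phase $0$. Pull back each $E_i$ to the cell coordinates at the beginning of the step. This multiplies its $C^r$ norm by at most $n^C$. Indeed, the iterates of the radial gate have derivatives $O(n^k)$ of order $k$, which are bounded in cell coordinates. Their inverse differential is a product of $\log_2n$ uniformly bounded matrices, and a derivative of order $r$ affects at most $r$ factors. Now divide the gates into two classes.

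\emph{Gates outside the passes over the fast clock.} Along the orbits considered, the fast clock only waits or rotates during these gates. The register contents are determined by $(\kappa,j)$ and the current letter $a$. So the sum of their errors is an error system with position $(\kappa,j)$ and parameter $\theta=2\pi\beta/n$.

\emph{Gates inside these passes.} Now the middle clock only waits. The register contents are determined by $\kappa$, $\beta$ and the entry $a'$ of the column word. Sum these errors over the two ticks which execute an inserted idle letter and the following letter $a'$. These ticks read only $a'$ and its two idle neighbours. So in $\lambda^p$-units we obtain an error system with letter $a'$, position $\kappa$ and parameter $\theta=2\pi j/n$.

There is one exception to these descriptions. When $(\kappa,j)=0$, the bits computed by Flag are different. This happens only in the first and last ticks, and only in block~5. For those gates, use the error $0$ in the first class. In the second class, use the error obtained with the second bit in its usual state. Set aside the difference from the true errors.

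Both error systems have norm at most $n^{C+C_*}\delta$, and $\omega\leq4\pi/n$. Apply Proposition~\ref{zoom} to the tick words for the first system, and to the column words for the second. The first-order error of each piece becomes a coboundary plus a term of $C^r$ norm at most
\[
n^{C+C_*}(n^{1-p}+\lambda^m)\,\delta\leq\delta/2 ,
\]
once $p$ and then $m$ are large. The fields $X$ are periodic along the cycle. So the changes of coordinates $\id+X$ between the pieces, cut off outside $2\cB$, remove all the coboundaries.

No derivatives are lost in passing from first-order errors to compositions. Split each pulled-back error into its Taylor polynomial of degree less than $m$ and a remainder. In inner coordinates the remainders have total $C^r$ norm at most $n^{C+C_*}\lambda^m\delta$. The polynomial parts are smooth. Apart from a bounded multiple of that total, the higher-order terms are therefore $\delta^2$ times a polynomial bound. They are $o(\delta)$ for large $L$, as are the approximation errors for large $K$.

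\emph{The exceptional terms.} The differences set aside belong to the first and last pieces. The hub at phase $0$ belongs to the last piece. Near $Q$ its partial products are linear, so its errors there are multiplied by at most $n^C$. Include this near-identity map in the last piece, cutting it off outside a neighbourhood of $Q$. All these terms come from gates whose errors are at most $\delta$. Their total is at most $n^C\delta$, with $C$ independent of $C_*$. Take $C_*=C+1$.
\end{proof}

\subsection{The diffeomorphism of $M$}\label{global}

Work in a chart of $M$ identified with $\R^D$. Place $N$ copies of $F$, scaled by $c$, at distinct points of the $v_2$-axis in the unit disc. For small $c$ they have disjoint supports. Cut off their gates in the remaining clock variables, outside a neighbourhood of $\cZ_2$. Call the copies \emph{towers}, and their product $F_*$.

Choose a closed curve $\cC_{-1}$ in $\{v_1\geq20c,\ \rho\leq2\}$ that shares the segment $S^-$ with the curve of each tower. Define its covering as before, with each main interval mapped into its own shared segment. Define the \emph{top hub} $H_*=\mathrm{Wind}\circ\mathrm{Sort}\circ\mathrm{Kick}\circ\mathrm{Sort}$ as in Section~\ref{hubsec}, measuring radii of order $c$ from the nearest tower. All its gates are uncut for $\zeta_i$ in the discs of $\cZ_2$ whenever they do not otherwise involve $\zeta_i$, and are cut off further out.

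Let $\mathcal N$ be a thin compact neighbourhood, with smooth boundary and connected complement, of the union of $\cC_{-1}$ and the $N$ boxes
\[
\{\rho\leq30c,\ |u|\leq10c,\ Z\in c\cZ_2\}.
\]
Choose a small ball $\Sigma$ near $\cC_{-1}$, disjoint from $\mathcal N$ and the support of $F_*$, on which $|u|\leq5c$ and all penalties vanish.

The closure of $M\setminus\mathcal N$ has a Morse function which is maximal on the boundary and has a single local minimum, located in $\Sigma$. Choose a descending gradient-like field with positive divergence at all other critical points. Extend it by zero on $\mathcal N$, with profile $e^{-1/s}$, so that its divergence near $\partial\mathcal N$ is non-negative. Let $\Gamma$ be its flow for a long time $\tau$.

An orbit spends a bounded time outside neighbourhoods of $\mathcal N$ and of the critical points. So at points not sent into $\Sigma$, the Jacobian of $\Gamma$ is bounded below independently of $\tau$. It tends to infinity with $\tau$, uniformly over those of them that start outside a given neighbourhood of $\mathcal N$. We choose $\tau$ after $\lambda$ and set
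\[
f=\Gamma\circ H_*\circ F_* .
\]

\section{Proof of Theorem~\ref{main}}\label{proofs}

Let $g$ be sufficiently $C^r$-close to $f$. In each tower, $(\Gamma H_*)^{-1}g$ is the step of a system, which we call \emph{level $0$}. Proposition~\ref{renorm} gives systems of all levels $k\geq1$. A \emph{level-$k$ point} is a point of $W^+$ of phase $0$ at level $k-1$, written in inner coordinates. The top hub has level $-1$. We summarize the properties to be used.
\begin{itemize}
\item[(P1)] During $T^k$ iterates of $g$, a level-$k$ point undergoes the step $F$ and then enters the hub of level $k-1$, up to a $C^1$ error $\delta^{1/2}$. If it comes out as a level-$k$ point, the hubs above it act as described by their systems and the process repeats.
\item[(P2)] If two level-$k$ points of one tower lie in $W$ before and after a step, then their orbits stay within $O(2^{-k})$ of each other during these $T^k$ iterates.
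\end{itemize}
To see (P2), consider the map from the coordinates of one level, at the start of a piece, to the coordinates of the level above at any moment of that piece. It is $1/2$-Lipschitz. This follows from (c), and in the last hub from the smallness of $c$.

\subsection{Orbits on the track}

Let $\cC_k$ be the curve $\Pi^{-1}\cC$ at level $k$. Consecutive curves share a segment, up to the errors in (P1). The curves $\cC_0$ of the $N$ towers are joined by $\cC_{-1}$. We identify $\cC_k$ with $\cC$ by $\Pi$.

An arc leaving the hub of level $k$ is \emph{admissible on $\cC_k$} if it is within $\eta^{1/2}$, in $C^1$, of a path in $\cC_k$ with unit speed for $\vartheta$. It may go around several times. We divide the future of a point of $\cC_k$ into \emph{transitions}, of three kinds.
\begin{enumerate}
\item The point lies in an extended segment. It next meets the hub of the other curve containing that segment, which applies its covering. The level changes by $\pm1$.
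\item The point lies neither in an extended segment nor in $3\leq\rho\leq7$. The hub of a neighbour may move it along $\cC_k$ into a collar, with slope at least $1$. Then the hub of level $k$ applies $h$.
\item The point lies in $3\leq\rho\leq7$. It drifts by $\sigma$ at each step, and the letters do not affect it. While $\rho<4$ the clocks run and the hub waits for phase $0$. If $\rho<4$ after $T$ steps, the transition ends with an application of $h$. Otherwise the point reaches $\rho\geq4$, and at the following step Erasure resets $Z$. From then on $h$ is applied at every step. The transition ends, after a bounded number of further steps, with the first application of $h$ at $\rho>6.6$.
\end{enumerate}
In the third case the clocks may leave their marks while $4.3\leq\rho\leq6$. This does not affect $x$. There the penalties vanish on the track and $h$ is the identity. The variable $Z$ stays in $\cZ_1$, so the hub above does not react. The next Drift takes the point beyond the support of Guard.

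A transition is \emph{weak} if it starts in a main interval, and \emph{strong} otherwise.

\begin{lemma}\label{branches}
There is $K_0$, independent of $\Lambda$ and $\lambda$, with the following property. Each $\cC_k$ is divided into intervals $I$, called branches. They are of one kind each, and are weak or strong. The transition maps an admissible arc over $I$ to an admissible arc, expanding it by at least a number $\Lambda_I$. The image has at most $K_0$ subarcs over any branch, and
\[
\sum_{\rm weak}\Lambda_I^{-1}\leq K_0,\qquad\sum_{\rm strong}\Lambda_I^{-1}\leq K_0/\Lambda .
\]
Arcs over an extended segment need not be divided, and are expanded by at least $1+1/(2\Lambda)$.
\end{lemma}

\begin{proof}
Along the track, Sort and Kick are trivial and the contractions do not expand the variables they move. By \eqref{creep}, the unperturbed transitions therefore have $C^2$ bounds $n^C$ near the track, independent of $A$ and $A'$. Each ends with an uncut Wind. Since $\delta^{1/2}\ll\eta\ll n^{-C}$, admissibility is preserved. The expansion differs from that of the one-dimensional maps by a factor $1+o(1)$. The bound on subarcs follows from the bound on the degree of $h$.

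Only the third kind produces an unbounded number of branches. We have $(\sigma^t)'=(b\circ\sigma^t)/b$. Put $\rho_t=\sigma^{-t}(4)$. The points that first reach $\rho\geq4$ at step $t\geq1$ form boundedly many branches, with $\Lambda_I^{-1}=O(b(\rho_{t-1})/\Lambda)$. Since $b$ is increasing on $(3,4)$, we have $b(\rho_t)\leq\rho_{t-1}-\rho_t$. So these terms have sum $O(1/\Lambda)$.

The points that remain in $\rho<4$ for $T$ steps form boundedly many branches. If such a point ends at $\rho<3.5$, then $h'\geq\Lambda$ there. Otherwise its drift has expanded by at least $Tb(3.5)\geq\Lambda$, since its initial speed is at most $1/T$.
\end{proof}

\begin{proposition}\label{walk}
For almost every point of an admissible arc, the level tends to $+\infty$ in one of the towers. Each tower is obtained on a set of positive length.
\end{proposition}

\begin{proof}
We may assume that the arc goes around at most once. Use Lemma~\ref{branches} to sum over the sequences of branches and the choices of subarcs. The set of points with at least $t/5$ strong transitions among their first $t$ has length
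\begin{equation}\label{deviation}
O\big((2K_0^2)^t\Lambda^{-t/5}\big)=O(2^{-t})
\end{equation}
for large $\Lambda$, uniformly in the arc.

A weak transition ends in a segment $S^+$, so the next transition increases the level. No transition changes the level by more than one. Hence $t$ transitions, of which $s$ are strong, increase the level by at least $t-4s-2$. The first statement follows from \eqref{deviation} and the Borel--Cantelli lemma.

Next we show that some subarc is eventually mapped over a whole curve. An admissible arc lies over an extended segment, or misses the main intervals, or covers a collar. In the first case it grows by a definite factor. In the second case the longest image of its pieces is at least $\Lambda/K_0\geq2$ times as long. In both cases its length is bounded. So the third case eventually occurs, and the image of a collar covers the whole neighbouring curve.

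A whole curve contains collars leading to each of its neighbours. Therefore some subarc is mapped over $\cC_k$ in any prescribed tower, with $k$ as large as we like. On such an arc, going around once, discard the sets in \eqref{deviation} for all $t\geq k/2$. For large $k$ a set of positive length remains. Its points never leave the tower, and their levels tend to infinity.
\end{proof}

\subsection{Almost every other orbit reaches the track}

Consider a point entering a hub with $|y|\leq4$, $\rho\leq100$ and $Z\in\cZ_2$. We classify this passage using the unperturbed hub, in the coordinates $\Pi$. It is
\begin{itemize}
\item \emph{expanding} if one of the two Sorts ends with $6c<|u|<20$;
\item otherwise \emph{expelling}, if the second Sort ends with $|u|\geq20$;
\item otherwise \emph{capturing}, if $13c\leq\rho\leq30$ and $\rho\notin[4,6.2]$.
\end{itemize}
These three kinds of passage are called \emph{decisive}.

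In an expanding passage the point spends all but a bounded time of that Sort near $u=\pm10c$. So Sort has Jacobian at least a constant times $\lambda^{-A}$. If a passage is neither expanding nor expelling, then $|u|\leq6c$ after both Sorts and every penalty is less than $1$. Hence in a capturing passage the point lies in the tube and Wind is uncut. A neighbourhood of it is then smoothly foliated by arcs that become admissible, at once or at the hub of the neighbouring curve.

In a passage that is not decisive, there are two possibilities. Either $\rho\geq4$, and $\rho$ changes by $O(\iota)$. Or the point is, before and after, in the inner copy of $\cB$, and it leaves with inner coordinates
\begin{equation}\label{box}
\rho\leq14,\qquad|u|\leq6,\qquad Z\in\cZ_2 .
\end{equation}
In the latter case, if $\rho\leq8$ and $Z\in\cZ_1$ in inner coordinates, the hub has only applied Sort.

\begin{lemma}\label{outside}
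A level-$k$ point outside $W$ has a decisive passage, at level $k$ or $k-1$, within $T+10$ steps. The Jacobian up to that passage is at least $\eta^C$.
\end{lemma}

\begin{proof}
Follow the orbit as long as no such passage occurs. Without the hub of level $k$, the step preserves $W$. The hub of level $k-1$ is the identity on $W$. By the preceding discussion, the hub of level $k$ cannot move a point into $W$ except in a decisive passage. So the orbit stays outside $W$, up to the errors in (P1). After each step it satisfies \eqref{box}.

Suppose that $\rho\geq4$ after some Drift. Then $\rho\geq6.3$ after the next one. Erasure makes $Z$ almost zero, and the passage at level $k$ is decisive.

Assume now that $\rho<4$ throughout. Suppose that, in some plane of $Z$, the point is at cell distance more than $4$ from all marks or legal values. In this step or the next, that distance exceeds $5$, and Guard makes $u\geq24$. Then the passage at level $k$ or $k-1$ is expelling.

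Otherwise the configuration is legal and the clocks run. Phase $0$ is reached within $T$ steps. The point then enters the hub with $|y|\leq4$ and $\rho<4$. Being outside $W$, it is not in the inner copy of $\cB$. So the passage is decisive.

All but boundedly many of these steps are of the last type, and Lemma~\ref{bounds} covers the others. During the steps of the last type the letters follow a segment of the prescribed word. Its Jacobian is at least $\eta^C$, by (b) and Lemma~\ref{bounds}. The only other motions are Drift, the radial flows of Guard, and the Sort of level $k-1$. Each moves a variable lying outside the support of every letter that involves it. So they commute with the letters, and \eqref{creep} bounds their derivatives by $n^{\pm C}$. All consecutive compositions have polynomial bounds, so the estimate holds for the perturbed maps as well.
\end{proof}

At the top hub, we also call a passage decisive if the point lies outside the region classified above. Such a point, or an expelled one, leaves $H_*$ at a definite distance from $\mathcal N$. Then $\Gamma$ either sends it into $\Sigma$, where it is captured at the next iterate, or has an arbitrarily large Jacobian there. In the second case we count the passage as expanding. We take $\tau$ so large that it gains $\lambda^{-A}$ even after any loss in $F_*$ and $H_*$. After a top passage that is not decisive, the point lies in $\mathcal N$.

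\begin{proposition}\label{flush}
There is a nowhere dense set $\mathcal K\subset M$ such that almost every point outside $\mathcal K$ has a capturing passage. The orbit of a point of $\mathcal K$ stays in $W$ at every level of one tower.
\end{proposition}

\begin{proof}
An expelling passage at level $k\geq0$ is followed at once by a decisive passage at level $k-1$.

After an expanding passage at level $k$, another decisive passage occurs at a level at most $k+1$, within $O(T^{k+2})$ iterates. If the point finishes its step outside $W$, this is Lemma~\ref{outside}. Otherwise it has phase $0$, so it is a level-$(k+1)$ point. It lies outside the $W$ of that level, since there the hub is the identity and no passage is expanding. So the lemma applies at level $k+1$. For $k=-1$ we argue in the same way, since $\Gamma$ is the identity on $\mathcal N$.

Consider an orbit which has a decisive passage, at level $k$, but is never captured. It has infinitely many decisive passages. Among the first $t$, at least $(t-k-1)/2$ are expanding, and all have level at most $k+t$. Between consecutive ones the Jacobian loses at most a factor $\eta^C$. A change of coordinates between consecutive levels has Jacobian between $n^{-C}$ and $n^C$. So the Jacobian in $M$, from the first passage to the $t$-th, is at least
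\[
c_k\,(\eta^C\lambda^{-A/2})^t,\qquad c_k>0 .
\]
The $t$-th passage takes place at one of $O(T^{k+2t+2})$ moments. For each moment, the map from the first passage to it is a diffeomorphism of $M$. So, for a fixed first passage, the set of such orbits has volume at most a constant times
\[
(T^2\eta^{-C}\lambda^{A/2})^t .
\]
This tends to zero when $A$ is large. There are countably many choices of the first passage, so these orbits form a null set.

Let $\mathcal K$ be the set of points whose full orbit has no decisive passage. A capturing passage is also followed by others. So it remains to describe $\mathcal K$.

Let $z\in\mathcal K$. By Lemma~\ref{outside}, $z$ lies in $W$ at level $0$ of some tower, with some phase $t_0$. Going back $t_0$ steps gives a level-$1$ point. It must again lie in $W$, with some phase $t_1$, and so on. By (P2), two points of $\mathcal K$ with the same tower and the same $t_0,\dots,t_{k-1}$ are within $O(2^{-k})$ of each other. Points for which these data differ are separated by a positive distance depending only on $k$, since the components of $W$ are disjoint and compact. So the closure of $\mathcal K$ is totally disconnected, and $\mathcal K$ is nowhere dense.
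\end{proof}

\subsection{The physical measures}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Omega_i$ be the set of points whose orbit, for every $k$, eventually stays in $W$ at level $k$ of the $i$-th tower. An orbit on the track whose level tends to infinity in that tower belongs to $\Omega_i$.

By (P2), the orbit of a point of $\Omega_i$ is eventually a succession of blocks of length $T^k$. Any two such blocks, from the same orbit or from different ones, stay within $O(2^{-k})$ of each other. Letting $k\to\infty$, we see that the empirical measures of all points of $\Omega_i$ converge to one invariant measure $\mu_i$. The measures $\mu_1,\dots,\mu_N$ are supported in different towers, so they are distinct.

By Propositions~\ref{flush} and \ref{walk} and Fubini's theorem, $\Omega_1\cup\dots\cup\Omega_N$ has full volume. Every non-empty open set contains a point with a capturing passage. It therefore contains an open subset smoothly foliated by arcs that become admissible. Each of these arcs meets every $\Omega_i$ in a set of positive length. By Fubini's theorem, every $B(\mu_i)\supset\Omega_i$ has positive volume in the given open set. Hence $\mu_1,\dots,\mu_N$ are exactly the physical measures of $g$, and their basins are intermingled.
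\end{proof}

\end{document}
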